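\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[$\Sigma$-invariants and quotients of relatively hyperbolic groups]{On the $\Sigma$-invariants and the quotients of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group that is hyperbolic relative to proper subgroups, and let $N$ be an infinite normal, or just commensurated, subgroup of type $FP$ over some commutative ring. We prove that $G/N$ is hyperbolic. Nothing is assumed about the geometry of $N$ or about the peripheral subgroups, which may map onto $G/N$. We deduce that the top Bieri-Neumann-Strebel-Renz invariant of a relatively hyperbolic group of type $FP$ contains no great circle. We also deduce that a finite volume manifold of pinched negative curvature never fibres over the $2$-torus with finitely dominated fibre.
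\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a non-zero commutative ring. A group $N$ has type $FP_n(k)$ if the trivial $kN$-module $k$ admits a projective resolution that is finitely generated up to dimension $n$. It has type $FP(k)$ if there is a resolution of finite length by finitely generated projectives. Every group with a finite classifying space has type $FP(k)$, and by the work of Bestvina and Brady \cite{BB} so do some groups that are not finitely presented.

For subgroups above the commutator these properties are governed by the $\Sigma$-invariants of Bieri, Neumann, Strebel and Renz \cite{BNS}, \cite{BR}. These are open subsets $\Sigma^n(G,k)$ of the character sphere $S(G)$, and the rational great circles in $\Sigma^n(G,k)$ correspond to the epimorphisms $G\to\Z^2$ with kernel of type $FP_n(k)$. The invariants were determined for right-angled Artin groups by Meier, Meinert and VanWyk \cite{MMV} and for Bestvina-Brady groups by Kochloukova and Mendon\c{c}a \cite{KM}. In both classes they often contain great circles. For the group of a finite volume hyperbolic $3$-manifold they never do, because $\Sigma^1$ is the projection of a union of open faces of the Thurston norm ball \cite{Th}, \cite{BNS}. We show that the top invariant behaves in this way for relatively hyperbolic groups of every dimension, as a consequence of a restriction on arbitrary quotients.

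Rips showed that every finitely presented group is the quotient of a hyperbolic group by a finitely generated normal subgroup \cite{Rips}. Kropholler and Llosa Isenrich obtained the quotients $\Z^m$ with finitely presented kernels \cite{KLI}. In the opposite direction, Mosher proved that the quotient is hyperbolic if the kernel is a non-elementary hyperbolic group \cite{Mosher}. His proof uses the boundary of the kernel to build a quasi-isometric section. This method was extended to relatively hyperbolic kernels by Pal \cite{Pal} and to metric bundles with hyperbolic fibres by Mj and Sardar \cite{MS}. Commensurated hyperbolic subgroups of hyperbolic groups were studied by Lazarovich, Margolis and Mj \cite{LMM}.

All these results need negative curvature in the kernel, and finiteness properties do not provide it. Italiano, Martelli and Migliorini found cusped hyperbolic $5$-manifolds that fibre over the circle, and derived from them a hyperbolic group with a non-hyperbolic normal subgroup that has a finite classifying space \cite{IMM}. Further examples, of type $FP(\mathbb Q)$ and of arbitrarily large dimension, were given by Kudlinska \cite{Kud}. See \cite{Kielak} for a survey of fibring.

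In this paper a group is called \emph{relatively hyperbolic} if it is finitely generated and hyperbolic relative to a finite collection of \emph{proper} subgroups. A subgroup $N\le G$ is \emph{commensurated} if $N\cap gNg^{-1}$ has finite index in $N$ for every $g\in G$. Then $G/N$ is the vertex set of a locally finite graph, the coset graph, which is a Cayley graph of the quotient when $N$ is normal. Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a relatively hyperbolic group and let $N$ be an infinite commensurated subgroup of type $FP(k)$, for some non-zero commutative ring $k$. Then the coset graph of $G/N$ is hyperbolic. In particular, if $N$ is normal, then $G/N$ is a word hyperbolic group.
\end{theorem}

Note that the conclusion is not a relative one. The peripheral subgroups are arbitrary, and in the natural examples, such as fibred cusped manifolds, their images have finite index in $G/N$. Hyperbolicity relative to these images would therefore say nothing. Theorem \ref{main} is also a criterion for the failure of relative hyperbolicity: no extension of an infinite group of type $FP(k)$ by a non-hyperbolic group is relatively hyperbolic, whatever the action.

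The first application concerns the $\Sigma$-invariants.

\begin{cor}\label{sigma}
Let $G$ be a relatively hyperbolic group of type $FP(k)$ and let $n\ge \operatorname{cd}_k G$, $n\geq 1$.
\begin{enumerate}
\item If $[G,G]\subseteq K\subseteq G$ and $K$ has type $FP_n(k)$, then $G/K$ is virtually cyclic.
\item Every great circle of $S(G)$ meets $\Sigma^n(G,k)^c=S(G)\setminus\Sigma^n(G,k)$.
\item If $\dim S(G)\ge1$ and $\Sigma^n(G,k)^c$ is a spherical polyhedron, then its codimension in $S(G)$ is at most one.
\end{enumerate}
\end{cor}

The second application covers, among others, the real and complex hyperbolic manifolds of finite volume in all dimensions.

\begin{cor}\label{manifold}
Let $M$ be a complete connected Riemannian manifold of finite volume and pinched negative curvature. Let $M'\to M$ be a connected regular cover, other than the universal cover. If $M'$ is finitely dominated, then the deck group is word hyperbolic. In particular there is no fibration $M\to S^1\times S^1$ with connected, finitely dominated fibre.
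\end{cor}

Here is the idea of the proof of Theorem \ref{main}. As in \cite{BR}, we work with chain maps of free resolutions and keep track of their supports. A path in $G/N$ gives a chain map between resolutions placed on its two end cosets, and paths with the same ends give homotopic maps. If $G/N$ is not hyperbolic, then some geodesic admits many detours that are far from each other. We use the resulting cube of homotopies to deform the chain map of this geodesic. For each pair of points in the support of the new map, the geodesic of $G$ between them passes all but at most $\operatorname{cd}_kN$ of the detours while travelling inside peripheral cosets. We then show that a set of pairs with this property breaks up into small components. One of these components must carry a non-zero degree, and this forces $N$ to lie near a single peripheral coset, which is impossible.

The argument uses the finite length of the resolution, so it does not cover subgroups of type $FP_\infty(k)$ and infinite cohomological dimension. Unlike Mosher's, it does not produce a quasi-isometric section.

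Sections \ref{prelsigma} and \ref{prelrel} collect the known results that we need. In Section \ref{appl} we derive the corollaries and show that Theorem \ref{main} fails for acylindrically hyperbolic groups. The geodesic with many detours is constructed in Section \ref{detours}, and Theorem \ref{main} is proved in Section \ref{proof}.

\section{Preliminaries on the $\Sigma$-invariants}\label{prelsigma}

For a finitely generated group $G$, the sphere $S(G)$ consists of the non-zero homomorphisms $\chi:G\to\R$ up to positive scalars. A \emph{great circle} is the image in $S(G)$ of a $2$-dimensional subspace of $\Hom(G,\R)$. For $K\le G$ we put $S(G,K)=\{[\chi]\mid \chi(K)=0\}$. Writing $G_\chi$ for the monoid $\chi^{-1}[0,\infty)$, one defines
$$\Sigma^n(G,k)=\{[\chi]\in S(G)\mid k \text{ has type } FP_n \text{ as a } kG_\chi\text{-module}\}.$$
The next theorem is due to Bieri and Renz. For its statement over an arbitrary ring see \cite[Section 1.3]{Kielak}.

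\begin{theorem}\cite{BR}\label{BR}
Let $G$ be a group of type $FP_n(k)$, where $n\ge1$. Then $\Sigma^n(G,k)$ is open in $S(G)$. A subgroup $K\supseteq[G,G]$ has type $FP_n(k)$ if and only if $S(G,K)\subseteq\Sigma^n(G,k)$.
\end{theorem}

We also use the following standard facts \cite[Chapter VIII]{Brown}. A group of type $FP_n(k)$ and cohomological dimension at most $n$ over $k$ has type $FP(k)$. A group of type $FP(k)$ has a free resolution, possibly of infinite length, all of whose terms are finitely generated. A group with a finitely dominated classifying space has type $FP(\Z)$.

\section{Preliminaries on coset graphs and relatively hyperbolic groups}\label{prelrel}

\subsection{Coset graphs}
Let $X$ be a finite symmetric generating set of $G$ and let $N\le G$ be commensurated. The coset graph $Q$ has vertex set $G/N$, and distinct cosets $gN$, $gxN$ with $g\in G$, $x\in X$ are joined by an edge. It is connected and $G$ is transitive on its vertices. It is locally finite, because $NxN$ is a finite union of left cosets. Its quasi-isometry type does not depend on $X$.

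Add to $X$ a representative of each neighbour of the vertex $N$, together with the inverses of these elements. This does not change $Q$. From now on $X$ is the enlarged set, $d$ is the word metric on $G$ and $d_Q$ is the metric of $Q$. The projection $\pi:G\to Q$ is $1$-Lipschitz, and every edge path starting at $\pi(g)$ lifts to an edge path starting at $g$. In particular any two cosets of $N$ are at finite Hausdorff distance. Thus $G$ is a coarse bundle over $Q$, a point of view developed in \cite{MS} and \cite{Margolis}.

\subsection{Relative geodesics}
Let $G$ be hyperbolic relative to $P_1,\dots,P_s$. The left cosets $gP_i$ are called \emph{peripheral cosets}. A \emph{relative geodesic} is a geodesic in the Cayley graph of $G$ with respect to $X\cup P_1\cup\dots\cup P_s$. Two consecutive vertices of a relative geodesic either are at $d$-distance $1$ or lie in a common peripheral coset. We identify a relative geodesic with its ordered set of vertices. \emph{All distances in $G$ are measured with $d$.}

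\begin{theorem}\label{facts}
\begin{enumerate}
\item \cite[Thm.~3.26]{Osin1} There is $\nu\ge1$ such that in every triangle of relative geodesics each vertex of one side is within $\nu$ of a vertex of one of the other two sides.
\item \cite[Lemma 8.8]{Hruska} For each $L\ge1$ there is $\Delta$ with the following property. If $x_0,\dots,x_r\in G$ satisfy $|i-j|\le d(x_i,x_j)\le L|i-j|$ for all $i,j$, then every vertex of a relative geodesic from $x_0$ to $x_r$ is within $\Delta$ of some $x_i$.
\item \cite[Thm.~4.1 and Appendix]{DS} For each $\lambda\ge0$ there is $B(\lambda)$ such that the $\lambda$-neighbourhoods of two distinct peripheral cosets intersect in a set of diameter at most $B(\lambda)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{polygon}
Let $\nu$ and $\Delta$ be as above, for some $L\ge1$, and put $\kappa=2\nu+\Delta$.
\begin{enumerate}
\item In a polygon of relative geodesics with $K+1$ sides, each side lies within $(K-1)\nu$ of the union of the others.
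\item A relative geodesic from $x$ to $y$ lies within $d(x,y)+\Delta$ of each of its ends.
\item If corresponding ends of two relative geodesics are within $\lambda$ of each other, then the Hausdorff distance of the two geodesics is at most $\lambda+\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cut the polygon into triangles. For (2), apply Theorem \ref{facts}(2) to a $d$-geodesic. Part (3) follows from (1) with $K=3$ and from (2).
\end{proof}

For every pair $z=(x,y)\in G\times G$ we fix a relative geodesic $V(z)=V(x,y)$ from $x$ to $y$. We give $G\times G$ the maximum metric.

\section{Applications of Theorem \ref{main}: proofs of Corollaries \ref{sigma} and \ref{manifold}}\label{appl}

\subsection{Proof of Corollary \ref{sigma}}
(1) Since $\operatorname{cd}_kK\le n$, the group $K$ has type $FP(k)$. If $K$ is infinite, then the abelian group $G/K$ is hyperbolic by Theorem \ref{main}, hence virtually cyclic. If $K$ is finite, then $G$ is virtually abelian, so all cosets of any given subgroup are at finite Hausdorff distance from each other. By Theorem \ref{facts}(3) the peripheral subgroups, being proper, are finite. Hence $G$ is hyperbolic and therefore virtually cyclic.

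(2) Suppose that $\Sigma^n(G,k)$ contains a great circle. The circle is compact and $\Sigma^n(G,k)$ is open, so $\Sigma^n(G,k)$ also contains a great circle spanned by two characters with integer values. Let $K$ be the intersection of their kernels. Then $G/K\simeq\Z^2$ and the circle is $S(G,K)$. By Theorem \ref{BR} the group $K$ has type $FP_n(k)$, contrary to (1).

(3) A spherical polyhedron of codimension at least two lies in the image of a finite union of subspaces of $\Hom(G,\R)$ of codimension two. A generic plane meets each of them only in $0$, contrary to (2). \qed

\subsection{Proof of Corollary \ref{manifold}}
The group $G=\pi_1(M)$ is not virtually nilpotent, and it is hyperbolic relative to its cusp subgroups, which are virtually nilpotent \cite{Farb}. The cover $M'$ is aspherical and finitely dominated, so $N=\pi_1(M')$ has type $FP(\Z)$. As $N$ is non-trivial and torsion-free, it is infinite, and Theorem \ref{main} applies. The fibre of a fibration $M\to S^1\times S^1$ with connected fibre is homotopy equivalent to a regular cover with deck group $\Z^2$. This cover is not universal, since $G\not\simeq\Z^2$, so it is not finitely dominated. \qed

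\subsection{The hypotheses}
The subgroup $N$ has to be infinite, as $G=\Z^2*\Z$, $N=1$ shows. Type $FP(k)$ cannot be replaced by finite presentability, by \cite{KLI}.

Relative hyperbolicity cannot be replaced by acylindrical hyperbolicity. Let $A$ be the right-angled Artin group on $v_1,\dots,v_6$ in which $v_i$ and $v_j$ commute exactly when $|i-j|\le2$. Its defining graph is not a join, so $A$ is acylindrically hyperbolic \cite{Osin2}. It is the iterated amalgam of the four groups $\langle v_i,v_{i+1},v_{i+2}\rangle\simeq\Z^3$ over the subgroups $\langle v_{i+1},v_{i+2}\rangle$. Send $v_i$ to $(1,0)\in\Z^2$ for odd $i$ and to $(0,1)$ for even $i$. Every edge group is mapped isomorphically, so the kernel is free of rank $4$. Thus Theorem \ref{main} and Corollary \ref{sigma} both fail for $A$.

\section{Geodesics with many detours}\label{detours}

Let $\alpha$ be a geodesic in the coset graph $Q$ and let $p$ be a vertex of $\alpha$. An \emph{$R$-detour of $\alpha$ at $p$} is a concatenation of at most six geodesics, whose ends lie on $\alpha$ on opposite sides of $p$, and all of whose vertices are at distance greater than $R$ from $p$.

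In the next proposition it is essential that $S$ does not depend on $T$. The second step of the proof is a form of the familiar projection argument of \cite{Behrstock}.

\begin{prop}\label{many}
Suppose that $Q$ is not hyperbolic. For all $m,R\ge1$ there is $S$ such that for every $T$ there is a geodesic in $Q$ that has $R$-detours of length at most $S$ at $m$ vertices whose pairwise distances are at least $T$.
\end{prop}

\begin{proof}
Consider the bi-infinite words over $X$ each of whose finite subwords labels a path that projects to a geodesic of the same length in $Q$. They form a closed shift-invariant set. It is non-empty by compactness, since $Q$ is infinite and geodesics lift. A word in a minimal closed invariant subset gives a bi-infinite geodesic $\ell$ in $Q$ such that every finite subpath of $\ell$ has infinitely many $G$-translates that are again subpaths of $\ell$.

If $\ell$ has an $R$-detour, its translates prove the proposition. So assume that it has none. Call a translate of a finite subpath of $\ell$ a \emph{bridge}. For a bridge $\sigma$ and a vertex $x$, choose a vertex $x^\sigma$ of $\sigma$ nearest to $x$. We claim the following.

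\smallskip
$(*)$ \emph{Let $\gamma$ be a concatenation of at most four geodesics from $x$ to $y$. If $d_Q(x^\sigma,y^\sigma)\ge6R$, then $\gamma$ passes within $4R$ of each vertex of $\sigma$ from $x^\sigma$ to $y^\sigma$. If $x\in\sigma$, then $\gamma$ passes within $6R$ of each such vertex in any case.}
\smallskip

Indeed, let $w\in\sigma$ lie between $x^\sigma$ and $y^\sigma$, at distance greater than $2R$ from both. The path $[x^\sigma,x]\,\gamma\,[y,y^\sigma]$ is not an $R$-detour, so it has a vertex $u$ with $d_Q(u,w)\le R$. If $u\in[x^\sigma,x]$, then $x^\sigma$ is also nearest to $u$, whence $d_Q(x^\sigma,w)\le2R$, which is false. Likewise $u\notin[y,y^\sigma]$. So $u\in\gamma$, and $(*)$ follows.

Put $R'=200R$. Since $Q$ is not hyperbolic, there is a geodesic triangle with a side $[a,b]$ and a vertex $p\in[a,b]$ at distance at least $R'$ from the other two sides. Let $\Pi$ be its perimeter. By transitivity we can place translates of the triangle, with corresponding points $a_j,b_j,p_j$ for $0\le j\le m+1$, so that $b_j$ is joined to $a_{j+1}$ by a bridge $\sigma_j$ of length $T'$. Here $T'$ is as large as we please compared with $T$, $\Pi$ and $R$. Put
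$$b'_j=p_j^{\sigma_j},\qquad a'_{j+1}=p_{j+1}^{\sigma_j}\qquad(0\le j\le m).$$

\emph{Step 1. The vertex $b'_j$ is within $6R$ of $[p_j,b_j]$, and $d_Q(b'_j,p_j)\ge R'-6R$.} Let $w$ be a vertex of $\sigma_j$ from $b_j$ to $b'_j$. By $(*)$, it is within $6R$ of both arcs of the triangle that join $b_j$ to $p_j$. If $w$ is within $6R$ of $[a_j,p_j]$, as well as of $[p_j,b_j]$, then $d_Q(w,p_j)\le12R$. Otherwise $w$ is within $6R$ of one of the other two sides, and $d_Q(w,p_j)\ge R'-6R$. The last inequality holds for $w=b_j$. Moving along $\sigma_j$ one edge at a time, we see that it holds for $w=b'_j$.

The analogous statement holds for $a'_j$. Hence $b'_j$ and $a'_{j+1}$ are within $\Pi+6R$ of opposite ends of $\sigma_j$, and for $1\le j\le m$
\begin{equation}\label{straight}
d_Q(a'_j,b'_j)\ge d_Q(a'_j,p_j)+d_Q(p_j,b'_j)-24R.
\end{equation}

\emph{Step 2. If $i\le j\le m$, then $d_Q(p_i^{\sigma_j},b'_j)<6R$.} We use induction on $j$, the case $j=i$ being trivial. Let $j>i$. By the inductive hypothesis and $(*)$ for $\sigma_{j-1}$, a geodesic $[p_i,p_j]$ passes within $4R$ of $a'_j$. If the assertion failed for $j$, then by $(*)$ for $\sigma_j$ this geodesic would also pass within $4R$ of $b'_j$. As it ends at $p_j$, we would get
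$$d_Q(a'_j,b'_j)\le|d_Q(a'_j,p_j)-d_Q(b'_j,p_j)|+16R.$$
This contradicts (\ref{straight}) and Step 1.

Symmetrically, $d_Q(p_i^{\sigma_j},a'_{j+1})<6R$ if $i>j$. So by $(*)$, whenever $i\le j<i'$, every geodesic $[p_i,p_{i'}]$ passes within $10R$ of $b'_j$ and of $a'_{j+1}$. In particular the pairwise distances of the $p_i$ tend to infinity with $T'$.

\emph{Step 3. The detours.} Let $\alpha$ be a geodesic from $p_0$ to $p_{m+1}$ and let $1\le j\le m$. By Steps 1 and 2 there are vertices $u,v\in\alpha$, $u_1\in[a_j,p_j]$ and $v_1\in[p_j,b_j]$ with
$$d_Q(u,u_1),\ d_Q(v,v_1)\le16R,\qquad d_Q(u_1,p_j),\ d_Q(v_1,p_j)\ge R'-12R.$$
Let $p'_j$ be the vertex of $\alpha$ between $u$ and $v$ with $d_Q(u,p'_j)=d_Q(u_1,p_j)$. Its distance from $u$ and from $v$ is at least $R'-44R$. There are two paths that go from $u$ to $u_1$, then along the triangle to $v_1$, and then to $v$. Each has length at most $S=\Pi+32R$ and consists of at most six geodesics.

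If $d_Q(p'_j,p_j)\le R'/2$, take the path that goes round through the other two sides. It stays at distance at least $R'-28R$ from $p_j$, so it is an $R$-detour at $p'_j$. If $d_Q(p'_j,p_j)>R'/2$, take the path that follows $[a_j,b_j]$. For $w\in[u_1,v_1]$ we have
$$d_Q(w,p_j)=|d_Q(u_1,w)-d_Q(u,p'_j)|\le d_Q(w,p'_j)+16R.$$
Hence $R'/2<2d_Q(w,p'_j)+16R$, and this path is an $R$-detour at $p'_j$.

Finally $d_Q(p'_j,p_j)\le2\Pi+16R$. So the $p'_j$ are pairwise at distance at least $T$ if $T'$ is large enough.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

Let $G$, $N$ and $k$ be as in Theorem \ref{main}, and suppose for a contradiction that $Q$ is not hyperbolic. Let $\mathsf d$ be the length of a finite projective resolution of $k$ over $kN$, and put
$$m=2\mathsf d+1.$$

\subsection{Chain maps between the cosets}
Let $\mathbf F\to k$ be a resolution by finitely generated free $kN$-modules with fixed bases, where $F_0=kN$ and the augmentation $\varepsilon$ is the usual one. Mapping $\mathbf F$ to the resolution of length $\mathsf d$ and back, we obtain a chain endomorphism $e$ of $\mathbf F$ that lifts $\mathrm{id}_k$ and vanishes in degrees greater than $\mathsf d$.

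We have $kG\otimes_{kN}\mathbf F=\bigoplus_{q\in G/N}\mathbf F_q$. Here $\mathbf F_q$ has a $k$-basis consisting of the elements $g\otimes f$, where $g\in q$ and $f$ is a basis element of $\mathbf F$. We call $g\otimes f$ a \emph{cell} with \emph{position} $g$. The complex $\mathbf F_q$ is a free resolution of $k$, finitely generated in each degree, over every subgroup of finite index in the stabilizer $G_q$. The map $e$ induces an endomorphism of each $\mathbf F_q$, again called $e$.

Let $\varphi:\mathbf F_q\to\mathbf F_{q'}$ be a homogeneous $k$-linear map. Its \emph{support} $\supp\varphi\subseteq q\times q'$ is the set of pairs $(x,y)$ such that a cell with position $y$ occurs in the image of a cell with position $x$. Only cells of degree at most $m+1$ will play a role, and only these are counted in this definition. The \emph{displacement} of $\varphi$ is the supremum of $d(x,y)$ over $\supp\varphi$. It is finite if $\varphi$ is equivariant for a subgroup of finite index in $G_q$, since such a subgroup has finitely many orbits of cells in each degree.

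For one oriented edge $(q,q')$ of $Q$ in each $G$-orbit, choose a $(G_q\cap G_{q'})$-equivariant chain map $\mathbf F_q\to\mathbf F_{q'}$ lifting $\mathrm{id}_k$. Translation by $G$ then gives a well-defined chain map for every oriented edge. For an edge path $\beta$ let $\theta_\beta$ be the composite of the maps of its edges. There are finitely many orbits of edges. So there is $L\ge1$ that bounds the displacements of all the edge maps, of $e$ and of the differential $\partial$.

\begin{lemma}\label{homotopy}
For every $S$ there is $D$ with the following property. If $\beta,\beta'$ are paths of length at most $S$ with the same ends, then $\theta_{\beta'}-\theta_\beta=\partial h+h\partial$ for a map $h$ of degree one and displacement at most $D$.
\end{lemma}

\begin{proof}
Both chain maps lift $\mathrm{id}_k$. Both are equivariant for the intersection $H$ of the stabilizers of all the vertices of $\beta$ and $\beta'$, so there is an $H$-equivariant homotopy between them. Since $N$ is commensurated, $H$ has finite index in each of these stabilizers, and the homotopy has finite displacement. There are only finitely many $G$-orbits of pairs $(\beta,\beta')$, and homotopies can be translated.
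\end{proof}

\subsection{The constants}\label{constants}
Take $\nu,\Delta,\kappa$ and $B(\cdot)$ from Theorem \ref{facts} and Lemma \ref{polygon} for the above $L$, and put
\begin{align*}
b&=2L+2\kappa, & \rho&=2b+B(b)+1,\\
a&=(7m+4)\nu+\Delta+mL, & R&=2(\rho+2a+mL+\kappa+1).
\end{align*}
Let $S$ be given by Proposition \ref{many} for $m$ and $R$, and let $D$ be given by Lemma \ref{homotopy} for $S$. Finally put
$$D'=3(D+a)+\kappa,\qquad T=R+2S+D'+4\kappa.$$

Proposition \ref{many} now provides a geodesic $\alpha=(q_0,\dots,q_n)$ with $R$-detours $\beta'_j$ of length at most $S$ at vertices $p_j=q_{t_j}$, for $1\le j\le m$, where $t_{j+1}-t_j\ge T$. Let $\beta_j$ be the subpath of $\alpha$ with the same ends as $\beta'_j$. It has length at most $S$, so we can write
$$\alpha=\alpha_0\,\beta_1\,\alpha_1\cdots\beta_m\,\alpha_m.$$
Let $h_j$ be the homotopy of Lemma \ref{homotopy} for $\beta_j$ and $\beta'_j$. Define the \emph{height} of $g\in G$ by
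$$t(g)=d_Q(q_0,\pi(g)).$$
This is a $1$-Lipschitz function. We call $j\in\{1,\dots,m\}$ a \emph{level}. The level $j$ is \emph{active} for a pair $z\in q_0\times q_n$ if $V(z)$ has a vertex $v$ with $|t(v)-t_j|\le\rho$.

\subsection{A chain map with few active levels}
Let $\mathbf E$ be the part of $\mathbf F_{q_0}$ in degrees $0$ and $1$.

\begin{prop}\label{omega}
There is a $k$-linear chain map $\omega:\mathbf E\to\mathbf F_{q_n}$ with $\varepsilon\omega=\varepsilon$ and finite displacement, such that every $z\in\supp\omega$ has the following properties.
\begin{enumerate}
\item[(A)] At most $\mathsf d$ levels are active for $z$.
\item[(B)] If $v$ precedes $v'$ in $V(z)$, then $t(v')\ge t(v)-D'$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. A cube of homotopies.} Let $\mathbf K=\Hom_k(\mathbf E,\mathbf F_{q_n})$, with the differential $\delta\varphi=\partial\varphi-(-1)^{|\varphi|}\varphi\partial$. Let $\mathbf I$ be the chain complex of an interval. It has generators $\underline0,\underline1$ in degree $0$ and $\iota$ in degree $1$, with $\partial\iota=\underline1-\underline0$. Put
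$$H_j(\underline0)=\theta_{\beta_j},\qquad H_j(\underline1)=\theta_{\beta'_j},\qquad H_j(\iota)=h_j.$$
For $c=c_m\otimes\dots\otimes c_1$ with $c_j\in\{\underline0,\underline1,\iota\}$ define
$$\Phi(c)=e\,\theta_{\alpha_m}H_m(c_m)\,\theta_{\alpha_{m-1}}\cdots H_1(c_1)\,\theta_{\alpha_0}|_{\mathbf E}.$$
By the Leibniz rule for composition, $\Phi:\mathbf I^{\otimes m}\to\mathbf K$ is a chain map. Because of the factor $e$,
\begin{equation}\label{vanish}
\Phi(c)=0\quad\text{if more than $\mathsf d$ of the $c_j$ are equal to }\iota.
\end{equation}

\emph{Step 2. Routes.} Let $z=(x,y)\in q_0\times q_n$ be within $mL$ of $\supp\Phi(c)$. Following cells through the factors of $\Phi(c)$, we obtain a sequence of points of $G$ from $x$ to $y$, which we call a \emph{route}. It is a concatenation of at most $7m+4$ pieces of the following kinds.
\begin{itemize}
\item Sequences with steps of length at most $L$ that project bijectively to a geodesic of $Q$. The geodesic is one of the $\alpha_j$, or $\beta_j$ with $c_j=\underline0$, or one of the at most six parts of $\beta'_j$ with $c_j=\underline1$.
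\item For each $j$ with $c_j=\iota$, a single step of length at most $D$ from the first coset of $\beta_j$ to its last coset. We call it the \emph{jump} over $\beta_j$.
\item At most three single steps of length at most $mL$ inside $q_0$ or inside $q_n$.
\end{itemize}
Theorem \ref{facts}(2) applies to the pieces of the first kind, since $\pi$ is $1$-Lipschitz. Together with parts (1) and (2) of Lemma \ref{polygon} it gives the following.

\smallskip
$(**)$ \emph{Every vertex of $V(z)$ is within $a$ of a point of the route, or within $D+a$ of the starting point of a jump.}
\smallskip

The same holds for a terminal part of the route and a relative geodesic joining its ends. A vertex that is within $D+a$ of the start of the jump over $\beta_i$ projects to within $S+D+a$ of $p_i$. By the choice of $T$, its height differs from $t_j$ by more than $R$ for all $j\ne i$.

\emph{Step 3. The definition of $\omega$.} For $z\in q_0\times q_n$ put $\chi_j(z)=1$ if $V(z)$ has a vertex $v$ with $d_Q(\pi(v),p_j)\le R/2$, and put $\chi_j(z)=0$ otherwise. We let $\chi_j$ act on $\mathbf K$ by multiplying each matrix coefficient by the value of $\chi_j$ at the corresponding pair of positions. This operator preserves degrees, but it need not commute with $\delta$.

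Let $\mathbf A$ be a chain complex, $\psi:\mathbf A\otimes\mathbf I\to\mathbf K$ a chain map and $\chi$ one of these operators. For homogeneous $u\in\mathbf A$ put
$$\psi_0(u)=\psi(u\otimes\underline0),\qquad\psi_1(u)=\psi(u\otimes\underline1),\qquad\eta(u)=(-1)^{|u|}\psi(u\otimes\iota).$$
Then $\delta\eta+\eta\partial=\psi_1-\psi_0$. Therefore
$$\psi_0+\delta\chi\eta+\chi\eta\partial=(1-\chi)\psi_0+\chi\psi_1+(\delta\chi-\chi\delta)\eta,$$
and this is a chain map $\mathbf A\to\mathbf K$ homotopic to $\psi_0$.

Start with $\Phi$ and apply this construction $m$ times, using $\chi_1,\dots,\chi_m$ in turn. The result is a cycle $\omega$ of degree $0$ in $\mathbf K$ that is homologous to $\Phi(\underline0\otimes\dots\otimes\underline0)=e\theta_\alpha|_{\mathbf E}$. So $\omega$ is a chain map and $\varepsilon\omega=\varepsilon$. Explicitly,
$$\omega=\sum_c\pm\,\omega_c,\qquad\omega_c=U_m(c_m)\cdots U_1(c_1)\Phi(c),$$
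where
$$U_j(\underline0)=1-\chi_j,\qquad U_j(\underline1)=\chi_j,\qquad U_j(\iota)=\delta\chi_j-\chi_j\delta.$$
In each case the support of $U_j(c_j)\varphi$ lies within $L$ of $\supp\varphi$. Hence $\supp\omega_c$ lies within $mL$ of $\supp\Phi(c)$, and so do the supports of the partial products. In particular $\omega$ has finite displacement.

\emph{Step 4. If some $c_j=\underline1$, then $\omega_c=0$.} Let $z$ be within $mL$ of $\supp\Phi(c)$. Each point of its route projects to $\beta'_j$, or to $\alpha$ outside the interior of $\beta_j$, or to some $\beta'_i$ with $i\ne j$. All of these are at distance greater than $R$ from $p_j$. By $(**)$, all vertices of $V(z)$ project to distance greater than $R-a>R/2$ from $p_j$. So $\chi_j(z)=0$, and the factor $U_j(\underline1)=\chi_j$ annihilates the partial product to which it is applied.

\emph{Step 5. Properties (A) and (B).} Let $z=(x,y)\in\supp\omega_c$. By Step 4 and (\ref{vanish}), we have $c_j=\iota$ for at most $\mathsf d$ levels $j$, and $c_j=\underline0$ for all the others. In particular the route projects to $\alpha$, and heights do not decrease along it.

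Suppose that $c_j=\underline0$. Because of the factor $1-\chi_j$, there is a pair $z'$ within $mL$ of $z$ with $\chi_j(z')=0$. Assume that $V(z)$ has a vertex $v$ with $|t(v)-t_j|\le\rho$. By $(**)$ and the remark after it, $v$ is within $a$ of a point of some coset $q_i$. Then $|i-t_j|\le\rho+a$, so $d_Q(\pi(v),p_j)\le\rho+2a$. By Lemma \ref{polygon}(3), some vertex of $V(z')$ projects to within $\rho+2a+mL+\kappa<R/2$ of $p_j$. This contradicts $\chi_j(z')=0$. So $j$ is not active, and (A) follows.

Now let $v$ precede $v'$ in $V(z)$. Choose a point $w$ of the route within $D+a$ of $v$. By Lemma \ref{polygon}(3), applied to the part of $V(z)$ from $v$ to $y$, the vertex $v'$ is within $D+a+\kappa$ of $V(w,y)$. Every vertex of $V(w,y)$ is within $D+a$ of the part of the route from $w$ to $y$. Hence
$$t(v')\ge t(w)-2(D+a)-\kappa\ge t(v)-D',$$
which is (B).
\end{proof}

\subsection{Connected sets of pairs}
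Put $\Omega=\supp\omega$. Two pairs are \emph{adjacent} if their distance is at most $2L$. Paths and connected subsets in $\Omega$ are defined by this relation. Our aim is the following.

\begin{prop}\label{small}
Let $\mathcal C\subseteq\Omega$ be connected. Then the first coordinates of the pairs in $\mathcal C$ lie within bounded distance of a single point or of a single peripheral coset.
\end{prop}

We say that $z\in\Omega$ \emph{skips} the level $j$ if $|t(v)-t_j|>\rho/2$ for all $v\in V(z)$. In that case let $f(z)$ be the first vertex of $V(z)$ of height greater than $t_j$, and let $l(z)$ be the vertex before it. These exist because the ends of $V(z)$ have heights $0$ and $n$. We have $d(l(z),f(z))>\rho$, so $l(z)$ and $f(z)$ lie in a common peripheral coset. It is unique, since $\rho>B(b)$, and we denote it by $Y_j(z)$.

\begin{lemma}\label{samecoset}
If $z$ and $z'$ are adjacent and both skip the level $j$, then $Y_j(z)=Y_j(z')$.
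\end{lemma}

\begin{proof}
Write $l,f,l',f'$ for $l(z),f(z),l(z'),f(z')$. By Lemma \ref{polygon}(3) there are vertices $l'',f''\in V(z')$ within $2L+\kappa$ of $l,f$ respectively. By the same lemma, the part of $V(z')$ up to $l''$ lies within $b$ of the part of $V(z)$ up to $l$. Since $b<\rho/2$, all its vertices have height less than $t_j$. On the other hand $t(f'')>t_j$. So $l'$ and $f'$ both lie on the part of $V(z')$ from $l''$ to $f''$.

By Lemma \ref{polygon}(3) once more, this part lies within $b$ of $\{l,f\}$. Comparing heights, we get $d(l,l')\le b$ and $d(f,f')\le b$. Thus $l$ and $f$ lie in the $b$-neighbourhoods of both cosets. As $d(l,f)>B(b)$, the cosets coincide.
\end{proof}

A path $z_0,\dots,z_s$ in $\Omega$ \emph{moves at the level $j$} if there is $v\in V(z_0)$ such that
$$|t(v)-t_j|\le\rho/2,\qquad d(v,V(z_i))\le2\nu\ \text{ for } i<s,\qquad d(v,V(z_s))>2\nu.$$
Such a path has two useful properties. First, every $V(z_i)$, including $V(z_s)$, has a vertex within $2\nu+2L+\kappa\le b<\rho/2$ of $v$. So $j$ is active for every $z_i$. Second, write $z_i=(x_i,y_i)$ and apply Lemma \ref{polygon}(1) to the quadrilateral with corners $x_0,x_s,y_s,y_0$. It shows that
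\begin{equation}\label{sides}
v\ \text{ is within $2\nu$ of }\ V(x_0,x_s)\ \text{ or of }\ V(y_0,y_s).
\end{equation}

\begin{lemma}\label{pinned}
Let $\mathcal A\subseteq\Omega$ be a non-empty connected set that contains no path moving at the level $j$.
\begin{enumerate}
\item There is a set $Y$, either a ball of radius $2\nu$ or a peripheral coset, that meets $V(z)$ for all $z\in\mathcal A$.
\item Put $C=\rho+D'+6\nu+\Delta$. For all $(x,y),(x',y')\in\mathcal A$, the heights on $V(y,y')$ are at least $t_j-C$, and the heights on $V(x,x')$ are at most $t_j+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that some $z_0\in\mathcal A$ does not skip the level $j$, and take $v\in V(z_0)$ with $|t(v)-t_j|\le\rho/2$. Then $d(v,V(z))\le2\nu$ for all $z\in\mathcal A$, for otherwise an initial part of a path from $z_0$ to $z$ would move at the level $j$. In this case let $Y$ be the ball of radius $2\nu$ about $v$, and let $z^-=z^+$ be a vertex of $V(z)\cap Y$.

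If every pair in $\mathcal A$ skips the level $j$, then $Y=Y_j(z)$ does not depend on $z\in\mathcal A$, by Lemma \ref{samecoset}. In this case put $z^-=l(z)$ and $z^+=f(z)$. This proves (1).

In both cases $z^\pm\in V(z)\cap Y$, with $t(z^-)\le t_j+\rho$ and $t(z^+)\ge t_j-\rho$. Moreover a relative geodesic joining two points of $Y$ stays within $4\nu+\Delta$ of the set of its two ends. For a ball this is Lemma \ref{polygon}(2), and for a coset the geodesic has at most one edge.

Let $z=(x,y)$ and $z'=(x',y')$ be in $\mathcal A$. Go from $y$ to $z^+$ along $V(z)$, then to $z'^+$ along a relative geodesic, and then to $y'$ along $V(z')$. By (B), all vertices on the way have height at least $t_j-\rho-D'-4\nu-\Delta$. By Lemma \ref{polygon}(1), $V(y,y')$ lies within $2\nu$ of these vertices. This gives the first bound in (2). The second follows in the same way from $z^-$ and $z'^-$.
\end{proof}

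\begin{proof}[Proof of Proposition \ref{small}]
We claim that $\mathcal C$ contains no path moving at the middle level $\mathsf d+1$. Suppose that it contains one, say $\mathcal A_0$. For $0\le r\le\mathsf d$ we construct a path $\mathcal A_r$ and a set $J_r$ of $r+1$ consecutive levels containing $\mathsf d+1$, such that
\begin{itemize}
\item all levels in $J_r$ are active for all pairs of $\mathcal A_r$, and
\item $\mathcal A_r$ moves at some level in $J_r$.
\end{itemize}
We start with $J_0=\{\mathsf d+1\}$.

Let $r<\mathsf d$, and let $\mathcal A_r=(z_0,\dots,z_s)$ move at the level $i\in J_r$, with associated vertex $v$. Consider the two cases of (\ref{sides}). If $v$ is within $2\nu$ of $V(y_0,y_s)$, put $j=\max J_r+1$. Then $j\le m$ and
$$t_j-t_i\ge T>C+\rho/2+2\nu.$$
So $V(y_0,y_s)$ has a vertex of height less than $t_j-C$. Otherwise $v$ is within $2\nu$ of $V(x_0,x_s)$, and we put $j=\min J_r-1\ge1$. Then $V(x_0,x_s)$ has a vertex of height greater than $t_j+C$.

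In both cases the conclusion of Lemma \ref{pinned}(2) fails for the set of pairs of $\mathcal A_r$ and the level $j$. So this set contains a path $\mathcal A_{r+1}$ that moves at the level $j$, and we put $J_{r+1}=J_r\cup\{j\}$. This completes the construction.

Every pair of $\mathcal A_{\mathsf d}$ has at least $\mathsf d+1$ active levels. This contradicts (A), and the claim is proved.

By Lemma \ref{pinned}(1), there is now a ball or a peripheral coset $Y$ that meets $V(x,y)$ for all $(x,y)\in\mathcal C$. By Lemma \ref{polygon}(2) we have $d(x,Y)\le d(x,y)+\Delta$. This is bounded, because $\omega$ has finite displacement.
\end{proof}

\subsection{End of the proof}
For a connected component $\mathcal C$ of $\Omega$, let $\omega_{\mathcal C}:\mathbf E\to\mathbf F_{q_n}$ be obtained from $\omega$ by keeping only the matrix coefficients whose pair of positions lies in $\mathcal C$. Each matrix coefficient of the equation $\partial\omega=\omega\partial$ involves only coefficients of $\omega$ whose pairs of positions are within $L$ of one fixed pair. Those that are non-zero therefore belong to a single component. It follows that every $\omega_{\mathcal C}$ is a chain map.

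There is one $0$-cell of $\mathbf E$ for each point of $q_0$, and the difference of any two $0$-cells is a boundary. So $\varepsilon\omega_{\mathcal C}$ takes the same value $\deg\mathcal C\in k$ on all of them. Evaluating $\varepsilon\omega=\varepsilon$ on one $0$-cell gives $\sum_{\mathcal C}\deg\mathcal C=1$, where only finitely many terms are non-zero. Choose $\mathcal C$ with $\deg\mathcal C\ne0$. Then every point of $q_0$ is the first coordinate of a pair in $\mathcal C$.

The coset $q_0$ is infinite. By Proposition \ref{small} it therefore lies within bounded distance of a peripheral coset $Y$. The peripheral subgroups are proper, so there is $g\in G$ with $gY\ne Y$. The coset $gq_0$ lies within bounded distance of $gY$, and it is at finite Hausdorff distance from $q_0$. Hence the infinite set $q_0$ lies in bounded neighbourhoods of both $Y$ and $gY$. This contradicts Theorem \ref{facts}(3). So $Q$ is hyperbolic, and Theorem \ref{main} is proved. \qed

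\end{document}
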